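\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lem}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{eg}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\db}{\overline{\partial}}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\C}{\mathbb C}
\newcommand{\lev}{\mathsf n}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A Donaldson--Uhlenbeck--Yau theorem]{A Donaldson--Uhlenbeck--Yau Theorem\\ for the Irreducible Quantum Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal O_q(G/L_S)$, for $0<q<1$, be an irreducible quantum flag manifold of any Lie type, with its Heckenberger--Kolb calculus. We prove that a holomorphic vector bundle which is equivariant for the modular circle action admits an irreducible invariant Hermite--Einstein metric if and only if it is stable. The metric is continuous, has finite energy, and is unique up to a scalar. Semistability is equivalent to the existence of approximate solutions. For subbundles of trivial bundles we identify the slope with the second coefficient of a $q$-deformed Hilbert function. Their stability, and that of their twists, is thus an algebraic condition on modules over the quantum homogeneous coordinate ring. As an application we obtain non-homogeneous abelian instantons on the quantum projective plane, some of which exist only above a critical value of $q$.
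\end{abstract}

\maketitle

\section{Introduction}

The Donaldson--Uhlenbeck--Yau theorem \cite{Don,UY} says that a holomorphic vector bundle on a compact K\"ahler manifold carries an irreducible Hermite--Einstein connection exactly when it is stable. It reduces a nonlinear equation to a question of algebraic geometry. Noncommutative analogues are known for two-tori \cite{CR,Pol}, for flat four-space \cite{KKO,NS}, and for finite quivers \cite{King}. Bhattacharya and Kontsevich \cite{BK} have placed equations of this kind in a common moment map framework.

The irreducible quantum flag manifolds are the natural curved spaces on which to ask the same question. They carry the de Rham complexes of Heckenberger and Kolb \cite{HK,HKdR}, and K\"ahler forms \cite{Mat,OB}. Their homogeneous modules have unique covariant holomorphic structures \cite{DKOSS}, and Schur's lemma makes the Chern connection \cite{BM} of an irreducible one Hermite--Einstein. The relative line modules satisfy the Borel--Weil theorem \cite{CDO}. Carotenuto and \'O~Buachalla \cite{CO} proved that their connections are bimodule connections, which makes it possible to twist arbitrary holomorphic modules. Recent work treats the Levi-Civita connection \cite{BGKO} and the Einstein condition \cite{MatE}. All of these results concern homogeneous objects. Beyond them there are the explicit instantons of D'Andrea and Landi on the quantum projective plane \cite{DL}, and the study of bundles on the quantum projective line in \cite{AKL}. We know of no earlier general existence theorem, or notion of stability, in this setting.

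We supply both, for all irreducible quantum flag manifolds and all $0<q<1$. No $\mathcal O_q(G)$-covariance is assumed. We do assume equivariance for one circle, the modular group of the Haar state. The Haar state is not a trace, and this assumption is what gives a bundle a Chern--Weil degree (see Remark~\ref{rem:equiv}). Our solutions satisfy the equation in the representation attached to the big Schubert cell, which is faithful and carries the Haar state. We prove that they are continuous on the whole quantum flag manifold and have finite energy. We do not prove higher regularity.

The proof starts from the fact that the calculus becomes inner on the big cell. For quantum projective space this goes back to Chu, Ho and Zumino \cite{CHZ}. The Hermite--Einstein equation then becomes King's equation for an infinite quiver, with unbounded operators and a condition at infinity. We solve it using Donaldson's functional, the regularisation of Uhlenbeck and Yau, and Simpson's blow-up argument \cite{Sim}. The classical a priori estimates use the fibrewise trace of an endomorphism, which does not exist here. We replace it by an argument with completely positive resolvents.

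\subsection{Summary of the paper}

Section~\ref{sec:prelim} collects the facts we need about the calculi and the Soibelman representations. In Section~\ref{sec:cell} we describe the calculus on the big cell and define subsheaves, their slopes $\mu$, and stability. In Section~\ref{sec:main} we prove the main result. All metrics are understood to be circle invariant.

\begin{Theorem}\label{thm:main}
Let $\F\neq0$ be an equivariant holomorphic bundle over an irreducible quantum flag manifold, with $0<q<1$.
\begin{enumerate}
\item $\F$ is stable if and only if it admits an irreducible Hermite--Einstein metric. This metric is unique up to a scalar.
\item $\F$ is semistable if and only if it admits metrics whose mean curvature is arbitrarily close in norm to $\mu(\F)$.
\end{enumerate}
All these metrics are continuous and have finite energy.
\end{Theorem}

In Section~\ref{sec:slope} we compute slopes algebraically. Here $\Gamma$ is the quantum homogeneous coordinate ring, $D\in\Gamma$ is the equation of the Schubert divisor, and $\mathcal O$ is the trivial line bundle. The function $P_N(k)$ is the $q$-dimension of the space of holomorphic sections of the twist $N(k)$, and $\delta$ is half the squared length of the crossed root.

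\begin{Theorem}\label{thm:hilb}
Let $\F$ be an equivariant holomorphic subbundle of a trivial bundle. Its subsheaves $N$ correspond bijectively to the circle invariant, $D$-saturated, graded right $\Gamma$-submodules of $\bigoplus_{k\ge0}H^0(\F(k))$. For $N\ne0$ and $k\to\infty$,
\[
\frac{P_N(k)}{P_{\mathcal O}(k)}=\frac{\rk N}{\rk\mathcal O}\Big(1+C\mu(N)\,q^{2\delta k}+o\big(q^{2\delta k}\big)\Big),
\]
where $C>0$ depends only on the quantum flag manifold.
\end{Theorem}

We finish with the ideal sheaves of the quantum projective plane.

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and states the results we use. Our conventions for $U_q(\mathfrak g)$ are those of \cite{CO}. In particular $\Delta(E_i)=E_i\otimes K_i+1\otimes E_i$.

\subsection{Quantum flag manifolds and line modules}

Let $\mathfrak g$ be simple, let $\alpha_x$ be a simple root with coefficient one in the highest root, and let $S$ consist of the other simple roots. Write $\varpi=\varpi_x$, let $\rho$ be the half sum of the positive roots, and put
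\[
t=q^2,\qquad \delta=(\varpi,\alpha_x)=(\rho,\alpha_x).
\]
Let $A=\mathcal O_q(G)$, with its compact $*$-structure, its Haar state $h$, and the action $X\triangleright c_{f,v}=c_{f,Xv}$ on matrix coefficients. We say that $c_{f,v}$ has \emph{biweight} $(\nu',\nu)$ if $f$ is supported on the weight space $\nu'$ and $v$ has weight $\nu$. Let $B=\mathcal O_q(G/L_S)$ be the algebra of $U_q(\mathfrak l_S)$-invariants, and $\overline B$ its $C^*$-closure.

The line module $\E_k$ consists of the $U_q(\mathfrak l_S^{\,\mathrm s})$-invariants with $\nu=k\varpi$. For $k\ge0$ it contains the space $\Gamma_k$ of coefficients $c_{f,v_k}$, where $v_k$ is a highest weight vector of $V_{k\varpi}$. We put $\Gamma=\bigoplus_k\Gamma_k$. By unitarity, $\Gamma_1$ has a basis of weight vectors $s_j$ with
\begin{equation}\label{eq:sphere}
\sum\nolimits_j s_js_j^*=1.
\end{equation}
Hence $\E_k=\Gamma_kB$. By \cite{CDO}, $\Gamma_k$ is the kernel of the covariant left $\db$-connection on $\E_k$. By \cite{CO}, this is a bimodule connection with invertible bimodule map. Composing with the inverse gives a right bimodule connection with the same kernel. So every right holomorphic module $\F$ has twists $\F(k)=\F\otimes_B\E_k$. We use right modules throughout.

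Let $0\neq D\in\Gamma_1$ have biweight $(w_0\varpi,\varpi)$, and put $y=DD^*\in B$. For $a$ of biweight $(\nu',\nu)$, triangularity of the $R$-matrix gives the standard relations
\begin{equation}\label{eq:normal}
aD=q^{e(a)}Da,\qquad aD^*=q^{e(a)}D^*a,\qquad e(a)=(w_0\varpi,\nu')-(\varpi,\nu).
\end{equation}

\subsection{The Heckenberger--Kolb calculi}

Let $\Omega^{(\bullet,\bullet)}$ be the Heckenberger--Kolb calculus. It is a covariant $*$-calculus on $B$, with $\mathrm d=\partial+\db$. We use the following properties \cite{CDO,HK,HKdR,Mat}.
\begin{enumerate}
\item The ideal $B^+=B\cap\ker\epsilon$ satisfies $B^+\Omega=\Omega B^+$. So $\Phi=\Omega/B^+\Omega$ is a graded $*$-algebra, and the coaction embeds $\Omega$ in $A\otimes\Phi$.
\item The $U_q(\mathfrak l_S)$-module $\Phi^{(0,1)}$ is irreducible. It has a weight basis $e_1,\dots,e_m$ such that $\db b=\sum_i(X_i\triangleright b)\otimes e_i$, with $X_i\in U_q(\mathfrak l_S^{\,\mathrm s})E_x$. The weights $\gamma_i$ of the $X_i$ are the positive roots containing $\alpha_x$.
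\item Both $\{e_i\wedge e_j^*\}$ and $\{e_j^*\wedge e_i\}$ are bases of $\Phi^{(1,1)}$.
\end{enumerate}
Thus $\Phi^{(1,1)}$ has a unique invariant functional up to scale. It induces a covariant bimodule map $\Lambda\colon\Omega^{(1,1)}\to B$, which up to scale is contraction with the K\"ahler form. Write $(0,1)$-forms as $\omega=\sum\omega_i\otimes e_i$. Since $\Phi^{(0,1)}$ is unitarisable, we can scale $\Lambda$ and the $e_i$ so that
\begin{equation}\label{eq:Lambda}
\Lambda(\omega\wedge\eta^*)=\sum\nolimits_i\omega_i\eta_i^*.
\end{equation}
The comodule $\Omega^{(0,1)}$ has no trivial summand, so
\begin{equation}\label{eq:stokes}
h(\Lambda\partial\omega)=0\qquad\text{for }\omega\in\Omega^{(0,1)}.
\end{equation}

\subsection{Soibelman representations}

We refer to \cite{KS} for this material. Restriction to the $i$th $\mathfrak{sl}_2$-subalgebra $U_i$ maps $A$ onto $\mathcal O_{q_i}(\mathrm{SU}_2)$. Let $u_{11},u_{21}$ be the coefficients of the highest weight vector of its fundamental representation. In the standard representation on $\ell^2(\mathbb N)$, the element $u_{21}$ acts on $|n\rangle$ as a non-zero constant times $q_i^n$. The element $u_{11}$ is an injective weighted shift $|n\rangle\mapsto|n+1\rangle$, with weights tending to one. Call the resulting representation $\pi_i$.

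Let $w=s_{i_1}\cdots s_{i_m}$ be a reduced word for the shortest Weyl group element with $w\varpi=w_0\varpi$. Let $\pi$ be the tensor product of $\pi_{i_1},\dots,\pi_{i_m}$, and let $\pi'$ be that of $\pi_{i_2},\dots,\pi_{i_m}$. They belong to the big cell and to the Schubert divisor. Denote their vacuum vectors $|0,\dots,0\rangle$ by $\xi$ and $\xi'$. Let $\HH$ be the algebraic span of the vectors $|n_1,\dots,n_m\rangle$.

Put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. These are the positive roots containing $-w_0\alpha_x$, and we number the $X_j$ so that $\beta_j=-w\gamma_j$. Then $\beta_1$ is simple and $\gamma_1$ is the highest root. The integers $d_j=(\rho,\beta_j)$ satisfy $d_1=\delta<d_j$ for $j>1$. We give $|n_1,\dots,n_m\rangle$ the
\[
\text{\emph{weight} }\sum n_j\beta_j,\qquad\text{\emph{level} }\lev=\sum n_j,\qquad\text{\emph{degree} }\sum n_jd_j.
\]
An element of biweight $(\nu',\nu)$ acts as an operator of weight $\nu'-w\nu$. The formula of Reshetikhin and Yakimov \cite{RY} for the Haar state restricts on $B$ to
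\begin{equation}\label{eq:haar}
h(b)=\Tr\big(t^{\deg}\pi(b)\big)\big/\Tr\big(t^{\deg}\big).
\end{equation}
So $\pi$ is faithful on $\overline B$, and the degree generates the modular group. We call the corresponding circle action the \emph{modular circle action}.

\begin{lem}\label{lem:dem}
\begin{enumerate}
\item The maps $\Gamma_k\to\HH$, $s\mapsto\pi(s)\xi$, are injective, and their images exhaust $\HH$.
\item For $s\in\Gamma_k$ we have $\pi'(s)\xi'=0$ if and only if $s\in\Gamma_{k-1}D$, where $\Gamma_{-1}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The Demazure module $V^j=U_{i_j}\cdots U_{i_m}v_k$ is stable under all $E_i$ and has the classical character \cite{Kas}. Let $\pi^j$ be the tensor product of $\pi_{i_j},\dots,\pi_{i_m}$. Clearly $\pi^j(c_{f,v_k})=0$ if $f$ vanishes on $V^j$. We show, by descending induction on $j$, that $f$ vanishes on $V^j$ as soon as $\pi^j(c_{f,v_k})$ kills the vacuum. This is trivial for the empty word.

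We may take $f$ to be a weight vector. Expanding the coproduct and using the inductive hypothesis, we get $\pi_{i_j}(c_{f,v})|0\rangle=0$ for all $v\in V^{j+1}$. The restrictions of these $c_{f,v}$ to $U_{i_j}$ form a finite-dimensional $E_{i_j}$-stable space. If it were non-zero, it would contain a non-zero biweight vector killed by $E_{i_j}$. Such a vector is a multiple of some $u_{11}^au_{21}^b$, and does not kill $|0\rangle$. So $f$ vanishes on $U_{i_j}V^{j+1}=V^j$.

Since $V^1=V_{k\varpi}$, the maps in (1) are injective. For large $k$, the multiplicity of $kw_0\varpi+\beta$ in $V_{k\varpi}$ is the number of ways of writing $\beta=\sum n_j\beta_j$. This proves (1).

The kernel in (2) is the annihilator of $V^2$. It contains $\Gamma_{k-1}D$, because $\pi'(D)=0$. Classically the Schubert divisor is the reduced zero locus of $D$, so this annihilator has dimension $\dim\Gamma_{k-1}$. As $A$ is a domain, (2) follows.
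\end{proof}

From now on we suppress $\pi$ and scale $D$ so that $D\xi=\xi$. By \eqref{eq:normal} and the lemma, $D=q^{\delta\lev}$, $y=t^{\delta\lev}$ and $B\xi=\HH$. In particular $\overline B$ contains the compact operators.

\section{Holomorphic bundles on the big cell}\label{sec:cell}

In this section we express the calculus and the curvature of a bundle through operators on graded spaces. We then define stability.

\subsection{The calculus is inner}

We regard forms as elements of $\operatorname{End}(\HH)\otimes\Phi$, and define
\[
\vartheta=(t^{-\delta}-1)^{-1}y^{-1}\db y=\sum\nolimits_iz_i\otimes e_i,\qquad\theta=\vartheta-\vartheta^*.
\]
The operator $z_i$ has weight $\beta_i$. So it raises the level by one and the degree by $d_i$. The operators $yz_i$ and $yz_i^*$ are bounded.

\begin{prop}\label{prop:inner}
\begin{enumerate}
\item For every form $\omega$ we have $\db\omega=[\vartheta,\omega]$ and $\partial\omega=-[\vartheta^*,\omega]$, with graded commutators.
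\item The coefficients of $\theta^2$ are scalars.
\item $\Lambda(\eta^*\wedge\omega)=-\sum_it^{d_i}\eta_i^*\omega_i$ for $\omega,\eta\in\Omega^{(0,1)}$.
\item $sz_i=q^{\delta k}z_is$ for $s\in\Gamma_k$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $\omega$ have a definite bidegree and left weight. By \eqref{eq:normal} there is a scalar $\zeta$ with $\omega y=\zeta y\omega$ and $(\db\omega)y=\zeta t^{-\delta}y\db\omega$. Apply $\db$ to the first identity and multiply on the left by $\zeta^{-1}y^{-1}$. This gives $(t^{-\delta}-1)\db\omega=[y^{-1}\db y,\omega]$. The formula for $\partial$ follows by taking adjoints.

2. Since $\mathrm d^2=0$, the coefficients of $\theta^2$ commute with $B$. They preserve the eigenspace $\C\xi$ of $y$, and $\xi$ is cyclic.

3. By weights, $\Lambda(e_j^*\wedge e_i)=-\kappa_i\delta_{ij}$ for some scalars $\kappa_i$. So $-\Lambda\partial\omega=\sum_i(\omega_iz_i^*-\kappa_iz_i^*\omega_i)$. Take $\omega=b(\db y)b'y$ with $b,b'\in B$, so that every term is bounded. Then \eqref{eq:stokes} and \eqref{eq:haar} give
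\[
\sum\nolimits_i(1-\kappa_it^{-d_i})\Tr\big(t^{\deg}\,b\,(yz_i)\,b'\,(yz_i^*)\big)=0.
\]
By continuity we may let $b$ and $b'$ be the projections onto weight spaces $\beta+\beta_i$ and $\beta$. Hence $\kappa_i=t^{d_i}$ whenever $z_i\ne0$. If $z_i=0$, then every $\omega_i$ acts as zero by (1), so the formula holds in any case. (Lemma~\ref{lem:growth} will show that no $z_i$ vanishes.)

4. Let $s$ be a weight vector, and apply $X_i$ to $sy=t^{e(s)}ys$. The element $s$ is invariant under $U_q(\mathfrak l_S^{\,\mathrm s})$, is killed by $E_x$, and has $K_x$-eigenvalue $q^{\delta k}$. So $s(X_i\triangleright y)=t^{e(s)}q^{\delta k}(X_i\triangleright y)s$. Now multiply on the left by $y^{-1}$ and use $y^{-1}s=t^{e(s)}sy^{-1}$.
\end{proof}

For a $(0,1)$-form $\omega$ we put
\[
\dv\omega=-\Lambda\partial\omega=\sum\nolimits_i\big(\omega_iz_i^*-t^{d_i}z_i^*\omega_i\big).
\]

\subsection{Graded modules}

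By a \emph{graded module} we mean an orthogonal algebraic direct sum $M=\bigoplus_{d\in\mathbb Z}M_d$ of finite-dimensional Hilbert spaces, with operators $Z_i$ of degree $d_i$. We require that $M_d=0$ for $d\ll0$ and that $\sum t^d\dim M_d<\infty$. Let $\chi_n$ be the projection onto the degrees $\le n$. For $X$ of degree zero put
\[
\tau(X)=\sum\nolimits_dt^d\Tr(X|_{M_d}),\qquad\text{and let}\qquad K=K(Z)=\sum\nolimits_i\big(Z_iZ_i^*-t^{d_i}Z_i^*Z_i\big).
\]
Telescoping gives
\begin{equation}\label{eq:flux}
-\tau(K\chi_n)=J_n(M):=\sum_i\ \sum_{d\le n<d+d_i}t^{d+d_i}\big\|Z_i|_{M_d}\big\|_2^2,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. So if $\tau(|K|)<\infty$, then $J_n(M)$ converges to a finite limit $J(M)$. For the module $(\HH,z)$, Proposition~\ref{prop:inner} gives $K(z)=-\Lambda\theta^2=-c$, where $c=\sum t^{d_i}\|z_i\xi\|^2$.

\begin{lem}\label{lem:growth}
The vector $\xi$ is cyclic for the $z_i$. In particular every $z_i\xi$ is non-zero, and $c>0$. Moreover, there are $\varrho>1$ and $c'>0$ such that $W=\sum z_iz_i^*$ satisfies $W\ge c'\varrho^{\lev}$ on all positive levels.
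\end{lem}

\begin{proof}
Expand the $(1,1)$-part of $\theta^2$ in the basis $e_i^*\wedge e_j$. This shows that $z_i^*z_j$ lies in the span of $1$ and the $z_kz_l^*$. Hence the graded subspace $\C\langle z\rangle\xi$ is also stable under the $z_i^*$. Its projection $\Pi$ therefore commutes with all $z_i$ and $z_i^*$.

For $b\in B$ of degree zero, the sum $\tau(\Pi\chi_n\dv\db b)$ telescopes as in \eqref{eq:flux}. It tends to zero by Cauchy--Schwarz, since $J_n$ and $\db b$ are bounded and $\tau(1)<\infty$. Thus the functional $\Tr(t^{\deg}\Pi\,\cdot)$ vanishes on $\dv\db B$.

The map $\dv\db$ is a comodule endomorphism of $B$. If it kills $b$, then \eqref{eq:stokes}, applied to $b^*\db b$, shows that the coefficients of $\db b$ act as zero. By \eqref{eq:Lambda} and faithfulness on $B$ we get $\db b=0$, so $b\in\Gamma_0=\C$. The isotypic components of $B$ are finite-dimensional, and hence $\dv\db B=\ker h$. So $\Tr(t^{\deg}\Pi\,\cdot)$ is a multiple of $h$. As $\overline B$ contains the compact operators, $\Pi=1$.

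Let $m_n$ be the least eigenvalue of $W$ on level $n$. By cyclicity, $m_n>0$ for $n\ge1$. From \eqref{eq:sphere} and Proposition~\ref{prop:inner}(4) we get $\sum_js_jWs_j^*=t^\delta W$. Each $s_j$ raises the level by an amount between $0$ and some fixed $l$. Therefore $t^\delta m_n\ge\min(m_n,\dots,m_{n-l})$ for $n>l$. Since $t^\delta<1$, this minimum is not $m_n$. So $m_n\ge t^{-\delta}\min(m_{n-1},\dots,m_{n-l})$, and we can take $\varrho=t^{-\delta/l}$.
\end{proof}

\subsection{Bundles, metrics and curvature}

Let $\mathfrak B\subseteq\overline B$ be the completion of $B$ in the norm $\|b\|+\|\mathrm db\|+\|\partial\db b\|$, and complete $\Omega^{(0,1)}$ in the norm $\|\omega\|+\|\mathrm d\omega\|$. Here forms are normed by the operator norms of their coefficients. The formulae of Proposition~\ref{prop:inner} extend to homogeneous elements of these completions. The powers of $y$ converge in $\mathfrak B$ to the projection onto $\C\xi$. So $\mathfrak B$ contains all finite matrices.

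\begin{defn}
An \emph{equivariant holomorphic bundle} is a module $\F=p\mathfrak B^r$ with a flat $(0,1)$-connection $p\db+a$. Here $\C^r$ is a $\mathbb Z$-graded Hilbert space, $p\in M_r(\mathfrak B)$ is a projection, and $a=pap$ is a matrix of completed $(0,1)$-forms. Both $p$ and $a$ are required to be circle invariant, that is, $p$ has degree $0$ and $a_i$ has degree $d_i$.
\end{defn}

To $\F$ we attach the graded module
\[
M=p(\C^r\otimes\HH),\qquad Z_i=pz_ip+a_i,\qquad Z=\sum\nolimits_iZ_i\otimes e_i.
\]
A homogeneous section $f$ is an operator $\HH\to M$, and the connection sends it to $Zf-f\vartheta$. Give the complement of $M$ the operators $(1-p)z_i(1-p)$. Then $M$ is a direct summand of the graded module
\begin{equation}\label{eq:tilde}
\widetilde M=(\C^r\otimes\HH,\ z+\tilde a),\qquad\tilde a=a+(2p-1)\db p.
\end{equation}
Both $\tilde a$ and $\dv\tilde a$ are bounded. Hence so is $K(z+\tilde a)=-c+\dv\tilde a+(\dv\tilde a)^*+K(\tilde a)$.

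A \emph{metric} is a positive operator $H$ of degree zero on $M$ such that $H$ and $H^{-1}$ are bounded. It pairs sections by $f^*Hf'$. It is \emph{continuous} if $H\in M_r(\overline B)$. Its Chern connection is
\[
\nabla f=\Theta f-f\theta,\qquad\Theta=Z-H^{-1}Z^*H.
\]
Indeed, this has the given $(0,1)$-part and satisfies $\mathrm d(f^*Hf')=(\nabla f)^*Hf'+f^*H\nabla f'$. Since $\nabla^2f=\Theta^2f-f\theta^2$, its \emph{mean curvature} is
\begin{equation}\label{eq:curv}
-\Lambda\nabla^2=H^{-1/2}(K_H+c)H^{1/2},\qquad K_H:=K\big(H^{1/2}ZH^{-1/2}\big).
\end{equation}
Norms of mean curvatures are taken with respect to $H$.

\begin{defn}
A metric is \emph{admissible} if its mean curvature is bounded, and \emph{Hermite--Einstein} if its mean curvature is a scalar. It is \emph{irreducible} if $M$ is not the $H$-orthogonal sum of two non-zero graded submodules.
\end{defn}

The standard metric $H=1$ is admissible.

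\begin{Remark}
By Proposition~\ref{prop:inner}(4), the right connection on $\E_k$, for $k\ge0$, is $e\mapsto q^{\delta k}\vartheta e-e\vartheta$. Its bimodule map is therefore $\omega\otimes e\mapsto q^{\delta k}\omega e$, and $\F(k)$ has the graded module $(M,q^{\delta k}Z)$. So twisting changes a mean curvature $R$ into
\[
t^{\delta k}R+c\big(1-t^{\delta k}\big).
\]
This accounts for the $q$-deformed additivity of curvature, for which \cite{CO} seeks an explanation. It also shows that the Hermite--Einstein condition, and stability as defined below, are unaffected by twisting.
\end{Remark}

\begin{Remark}\label{rem:equiv}
Without equivariance the integral of the curvature is not topological. On the Podle\'s sphere, let $p$ be the projection onto $\C\xi$, and let $a_1=\zeta p$ with $\zeta\in\C$. These holomorphic structures on a single module have mean curvature $c+(1-t)|\zeta|^2$.
\end{Remark}

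\subsection{Degree and stability}

Given a homogeneous orthonormal basis of a graded module, define
\[
w_{vv'}=t^{\deg v}\sum\nolimits_i|\langle v,Z_iv'\rangle|^2
\]
for basis vectors $v,v'$. Then $J_n$ is the sum of the $w_{vv'}$ with $\deg v'\le n<\deg v$. Let $H=e^u$ be a metric, and choose the basis to diagonalise $u$. For every finitely supported diagonal operator $\varphi$, the definition of $K_H$ gives
\begin{equation}\label{eq:test}
\tau\big((K_H-K)\varphi\big)=\sum\nolimits_{v,v'}w_{vv'}\big(e^{u_v-u_{v'}}-1\big)(\varphi_v-\varphi_{v'}).
\end{equation}
The \emph{energy} of $H$ is $\sum w_{vv'}(u_v-u_{v'})^2=\sum_i\tau([Z_i,u][Z_i,u]^*)$. It is finite exactly when the Chern connections of $H$ and of the standard metric differ by a square integrable form.

\begin{lem}\label{lem:energy}
Suppose that $\tau(|K|)$ and $\tau(|K_H|)$ are finite. Then $H$ has finite energy, $\tau(K_H)=\tau(K)$, and \eqref{eq:test} holds for $\varphi=u$.
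\end{lem}

\begin{proof}
Take $\varphi=u\chi_n$ in \eqref{eq:test}. The left side is bounded in $n$, and the pairs with $\deg v'\le n<\deg v$ contribute $O(J_n)$. Since $(e^x-1)x$ is comparable to $x^2$ on bounded sets, the energy is finite. By Cauchy--Schwarz, the sum of $w_{vv'}|u_v-u_{v'}|$ over those pairs now tends to zero. Let $n\to\infty$ with $\varphi=\chi_n$ and with $\varphi=u\chi_n$.
\end{proof}

A \emph{subsheaf} of $\F$ is a graded subspace $N\subseteq M$ stable under the $Z_i$. Fix an admissible metric and use it as the inner product of $M$. Let $\Pi$ be the projection onto $N$. The operator $K$ of the graded module $N$ is
\begin{equation}\label{eq:CW}
K^N=\Pi K\Pi-\sum\nolimits_i\Pi Z_i(1-\Pi)Z_i^*\Pi.
\end{equation}
The subtracted term is positive. It has finite trace by \eqref{eq:flux}, because $J_n(N)\le J_n(M)$. So $\tau(|K^N|)<\infty$, and for $N\ne0$ we can define
\[
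\rk N=\sum\nolimits_dt^d\dim N_d,\qquad\deg N=\tau(K^N+c)=c\rk N-J(N),\qquad\mu(N)=\frac{\deg N}{\rk N}.
\]
By Lemma~\ref{lem:energy} applied to $N$, these numbers do not depend on the admissible metric. We write $\mu(\F)=\mu(M)$.

\begin{defn}
The bundle $\F$ is \emph{stable} if $\mu(N)<\mu(\F)$ for all subsheaves $0\ne N\ne M$. It is \emph{semistable} if the weak inequality holds.
\end{defn}

\section{The correspondence}\label{sec:main}

In this section we prove an a priori estimate and a continuity theorem for admissible metrics, and deduce Theorem~\ref{thm:main}. Operators called $X$ or $Y$ have degree zero.

\subsection{A maximum principle}

On any graded module define
\[
\LL X=\sum\nolimits_i\Big(Z_iXZ_i^*+t^{d_i}Z_i^*XZ_i-\tfrac12\big\{Z_iZ_i^*+t^{d_i}Z_i^*Z_i,\,X\big\}\Big).
\]

\begin{lem}\label{lem:max}
Suppose that $K$ is bounded, and let $\lambda>0$.
\begin{enumerate}
\item If $Y$ is bounded and self-adjoint and $(1-\LL/\lambda)Y\le0$, then $Y\le0$.
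\item For every bounded $X$ there is a unique bounded $Y=R_\lambda X$ with $(1-\LL/\lambda)Y=X$. The map $R_\lambda$ is unital and completely positive.
\end{enumerate}
\end{lem}

\begin{proof}
1. In a basis diagonalising $Y$,
\[
t^{\deg v}\langle v,(\LL Y)v\rangle=\sum\nolimits_{v'}(w_{vv'}+w_{v'v})(Y_{v'}-Y_v).
\]
This is the Laplacian of a locally finite weighted graph. Its edges change the degree by a bounded amount, and those leaving the finite set $\{\deg\le n\}$ have bounded total weight $J_n$. By the Nash-Williams criterion \cite{LP}, each component is recurrent. So bounded subharmonic functions are constant on components. The function $\max(Y_v,0)$ is subharmonic, and strictly so wherever $Y_v>0$. Hence it vanishes.

2. Uniqueness follows from (1). On the finite-dimensional algebra of operators supported in degrees $\le n$, the map $\LL_n=\chi_n\LL$ has Lindblad form, and $\LL_n\chi_n\le0$. So $(1-\LL_n/\lambda)^{-1}$ is a completely positive contraction. Every degreewise limit point of $(1-\LL_n/\lambda)^{-1}(X\chi_n)$ solves the equation. By uniqueness the sequence converges, and $R_\lambda1=1$.
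\end{proof}

Write $\LL^0$ and $R^0_\lambda$ for these maps on $(\C^r\otimes\HH,z)$, and $\widetilde R_\lambda$ for the resolvent of the module \eqref{eq:tilde}. Let $\mathcal C$ be the degree zero part of $M_r(\overline B)$.

\begin{lem}\label{lem:feller}
\begin{enumerate}
\item $\|R^0_\lambda(1-\chi_n)\|\to0$ as $n\to\infty$.
\item $R^0_\lambda X\in\mathcal C$ for every bounded $X$. If $X\in\mathcal C$, then $R^0_\lambda X\to X$ in norm as $\lambda\to\infty$.
\item $\|\widetilde R_\lambda-R^0_\lambda\|=O(\lambda^{-1/2})$ as $\lambda\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $f=\varrho^{-\lev/2}$. Since $\sum t^{d_i}z_i^*z_i=W+c$, we have
\[
\LL^0f=\big(\varrho^{1/2}+\varrho^{-1/2}-2\big)Wf-c\big(1-\varrho^{-1/2}\big)f.
\]
So $\LL^0f+c\ge0$, and by Lemma~\ref{lem:growth} its least eigenvalue in degree $d$ tends to infinity. Given $\e>0$, we thus have $1-\chi_n\le\e(\LL^0f+c)$ for large $n$. Lemma~\ref{lem:max}(1) then applies to $Y=R^0_\lambda(1-\chi_n)+\e\lambda f-\e(c+\lambda)$. It gives $R^0_\lambda(1-\chi_n)\le\e(c+\lambda)$.

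2. The same identity for $W+c$ shows that $\LL^0$ acts on matrices over $B$ as $\dv\db$, entry by entry. It therefore preserves the finite-dimensional space of degree zero matrices over any isotypic component of $B$. There $1-\LL^0/\lambda$ is injective by Lemma~\ref{lem:max}, hence bijective, and its inverse tends to the identity. These spaces span a dense subspace of $\mathcal C$. So $R^0_\lambda$ preserves $\mathcal C$ and tends pointwise to the identity on it. For any bounded $X$, the finite matrix $X\chi_n$ lies in $\mathcal C$. By (1), $R^0_\lambda(X\chi_n)\to R^0_\lambda X$ in norm.

3. Work on the direct sum of the two modules. Let $U$ be the self-adjoint unitary exchanging the two copies of $\C^r\otimes\HH$. The non-zero corners of $\LL U$ are
\[
\tfrac12\big(\dv\tilde a-(\dv\tilde a)^*\big)-\tfrac12\sum\nolimits_i\big(\tilde a_i\tilde a_i^*+t^{d_i}\tilde a_i^*\tilde a_i\big)
\]
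and its adjoint. They are bounded, so $R_\lambda U-U=\lambda^{-1}R_\lambda\LL U=O(\lambda^{-1})$. The Schwarz inequality for unital completely positive maps gives
\[
\|R_\lambda(UX)-R_\lambda(U)R_\lambda(X)\|\le\|1-R_\lambda(U)^2\|^{1/2}\|X\|,
\]
and similarly for $XU$. Hence $\|R_\lambda(UXU)-UR_\lambda(X)U\|=O(\lambda^{-1/2})\|X\|$. Now take $X$ in a diagonal corner.
\end{proof}

\subsection{Admissible metrics}

\begin{prop}\label{prop:apriori}
Let $\F$ be an equivariant holomorphic bundle.
\begin{enumerate}
\item For every $C_0$ there is an $n$ such that all metrics $H=e^u$ with $\|K_H\|\le C_0$ satisfy $\|u\|\le\|u\chi_n\|+\log2$.
\item Every admissible metric is continuous.
\end{enumerate}
\end{prop}

\begin{proof}
Expanding both sides verifies the identities
\begin{align*}
\LL H&=\sum\nolimits_i[H,Z_i]H^{-1}[H,Z_i]^*-H^{1/2}K_HH^{1/2}+\tfrac12\{K,H\},\\
\LL H^{-1}&=\sum\nolimits_it^{d_i}[Z_i,H^{-1}]^*H[Z_i,H^{-1}]+H^{-1/2}K_HH^{-1/2}-\tfrac12\{K,H^{-1}\}.
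\end{align*}
Let $X$ be $H$ or $H^{-1}$, extended to $\widetilde M$ by either $0$ or $1$. Then $\LL X\ge-(C_0+\|K\|)\|X\|$. Lemmas~\ref{lem:max}(1) and~\ref{lem:feller}(3) give
\begin{equation}\label{eq:submean}
X\le R^0_\lambda X+\e_\lambda\|X\|,
\end{equation}
where $\e_\lambda=O(\lambda^{-1/2})$ depends only on $\F$ and $C_0$.

1. Extend by $0$. Choose $\lambda$ with $\e_\lambda\le1/4$, and then $n$ with $\|R^0_\lambda(1-\chi_n)\|\le1/4$. By \eqref{eq:submean}, $\|X\|\le\|X\chi_n\|+\|X\|/2$. Taking logarithms for $X=H^{\pm1}$ gives the claim.

2. Extend by $1$. Let $Y^\pm_\lambda\in\mathcal C$ be the right side of \eqref{eq:submean} for $X=H^{\pm1}$. Then
\begin{equation}\label{eq:sandwich}
(Y^-_\lambda)^{-1}\le H\le Y^+_\lambda.
\end{equation}
We take all limits along an ultrafilter with $\lambda\to\infty$, and let $\mathcal C^{**}$ act in the universal representation of $\mathcal C$. The pointwise weak$^*$ limit $Q$ of the $R^0_\lambda$ is a unital completely positive map into $\mathcal C^{**}$. It is the identity on $\mathcal C$, and hence a $\mathcal C$-bimodule map.

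The uniformly bounded elements $Y^\pm_\lambda-Q(H^{\pm1})=Q(Y^\pm_\lambda-H^{\pm1})$ are positive and tend weakly to zero. So they tend strongly to zero. Put $X_\lambda=H^{-1}(Y^+_\lambda-H)$. Then
\[
Q(X_\lambda)^*Q(X_\lambda)\le Q(X_\lambda^*X_\lambda)\le\mathrm{const}\cdot Q(Y^+_\lambda-H).
\]
Thus $Q(X_\lambda)=Q(H^{-1})Y^+_\lambda-1$ tends strongly to zero, and $Q(H^{-1})=Q(H)^{-1}$.

It follows that $Y^+_\lambda-(Y^-_\lambda)^{-1}$ tends weakly to zero in $\mathcal C$. By Mazur's theorem, these differences have convex combinations of arbitrarily small norm. By \eqref{eq:sandwich}, the same combinations of the $Y^+_\lambda$ approximate $H$ in norm. Hence $H\in\mathcal C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The last assertion of the theorem follows from Lemma~\ref{lem:energy} and Proposition~\ref{prop:apriori}. Put $\mu_0=\mu(\F)-c$. For every admissible $H$ we have $\tau(K_H-\mu_0)=0$. So the Hermite--Einstein equation reads $K_H=\mu_0$.

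\emph{Necessity.} If $\|K_H-\mu_0\|\le\e$, then \eqref{eq:CW} gives $\mu(N)\le\mu(\F)+\e$ for every non-zero subsheaf. So approximate solutions force semistability. If $K_H=\mu_0$, then $\mu(N)=\mu(\F)$ holds exactly when every $\Pi Z_i(1-\Pi)$ vanishes, that is, when $N^\perp$ is also a submodule. Hence a Hermite--Einstein metric is irreducible if and only if $\F$ is stable.

\emph{Uniqueness.} Use one irreducible solution as the inner product, and write another solution as $e^u$. By \eqref{eq:test} with $\varphi=u$, we have $u_v=u_{v'}$ whenever $w_{vv'}\ne0$. So the eigenspaces of $u$ are submodules, and $u$ is a scalar.

\emph{The regularised equation.} Let $\Psi(x)=e^x-1-x\ge0$. For $\e>0$ and bounded self-adjoint $u$ of degree zero put
\[
\mathcal M_\e(u)=\tau\big((K-\mu_0)u\big)+\sum\nolimits_{v,v'}w_{vv'}\Psi(u_v-u_{v'})+\tfrac\e2\tau(u^2).
\]
The middle term is a sum over $d$ and $i$ of the non-negative quantities $t^{d+d_i}\Tr\big(Z_i^*\Psi(\operatorname{ad}u)(Z_i)|_{M_d}\big)$. Each of them is continuous for degreewise convergence of $u$.

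On the finite-dimensional space of those $u$ supported in degrees $\le n$, the function $\mathcal M_\e$ is coercive. Let $u$ be a minimiser, so that $\mathcal M_\e(u)\le0$, and let $H=e^u$. On this space
\[
\mathcal M_\e=\sum_{i,d}t^{d+d_i}\Big(\big\|H^{1/2}Z_iH^{-1/2}|_{M_d}\big\|_2^2-\big\|Z_i|_{M_d}\big\|_2^2\Big)-\mu_0\tau(u)+\tfrac\e2\tau(u^2).
\]
Its derivative at $r=0$ along $r\mapsto H^{1/2}e^{rX}H^{1/2}$ is $\tau(X(K_H-\mu_0+\e u))$. Hence
\begin{equation}\label{eq:reg}
K_H-\mu_0+\e u=0
\end{equation}
in degrees $\le n$.

Suppose that the largest eigenvalue of $u$ is positive, with basis eigenvector $v$. Then $\deg v\le n$. Taking for $\varphi$ in \eqref{eq:test} the projection onto $v$, we get $\langle v,(K_H-K)v\rangle\ge0$. So $\e u_v\le\|K-\mu_0\|$ by \eqref{eq:reg}. The same argument applies to the smallest eigenvalue, and therefore
\begin{equation}\label{eq:bound}
\e\|u\|\le\|K-\mu_0\|.
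\end{equation}

Let $u_\e$ be a degreewise limit point of these minimisers as $n\to\infty$. It satisfies \eqref{eq:bound}, and it satisfies \eqref{eq:reg} in every degree. By Fatou's lemma, $\mathcal M_\e(u_\e)\le0$. The metrics $e^{u_\e}$ are admissible, with a curvature bound independent of $\e$. So \eqref{eq:reg} and Proposition~\ref{prop:apriori} give
\begin{equation}\label{eq:low}
\tau(u_\e)=0,\qquad\|u_\e\|\le\|u_\e\chi_{n_0}\|+\log2,
\end{equation}
with $n_0$ independent of $\e$.

\emph{Blow-up.} Suppose that $\ell_\e=\|u_\e\|\to\infty$ along a sequence $\e\to0$. After passing to a subsequence, $u_\e/\ell_\e$ converges degreewise to some $u$ with $\|u\|\le1$, and $\e\ell_\e$ converges to some $\eta\ge0$. By \eqref{eq:low}, $\tau(u)=0$ and $\|u\chi_{n_0}\|=1$. So $u$ is not a scalar.

The function $\Psi(\ell x)/\ell$ increases with $\ell$. Its limit $\Psi_\infty(x)$ is $+\infty$ for $x>0$ and $-x$ for $x\le0$. Divide $\mathcal M_\e(u_\e)\le0$ by $\ell_\e$, and bound the middle term below by using a fixed $\ell$ in place of $\ell_\e$. Letting first $\e\to0$ and then $\ell\to\infty$, we obtain
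\begin{equation}\label{eq:limit}
\tau\big((K-\mu_0)u\big)+\sum\nolimits_{v,v'}w_{vv'}\Psi_\infty(u_v-u_{v'})+\tfrac\eta2\tau(u^2)\le0.
\end{equation}
In particular $u_v\le u_{v'}$ whenever $w_{vv'}\ne0$. So the spectral subspaces $N^r=\{u\le r\}$ are subsheaves. Let $\Pi_r$ be their projections. Then $u=1-\int_{-1}^1\Pi_r\,\mathrm dr$, and the middle term of \eqref{eq:limit} equals
\[
\int_{-1}^1\sum\nolimits_i\tau\big(\Pi_rZ_i(1-\Pi_r)Z_i^*\Pi_r\big)\,\mathrm dr.
\]
By \eqref{eq:CW} and $\tau(K-\mu_0)=0$, inequality \eqref{eq:limit} becomes
\begin{equation}\label{eq:destab}
\int_{-1}^1\big(\deg N^r-\mu(\F)\rk N^r\big)\,\mathrm dr\ge\tfrac\eta2\tau(u^2).
\end{equation}

\emph{Sufficiency.} Let $\F$ be stable. Then the integrand in \eqref{eq:destab} is non-positive. It is negative on an interval, because $u$ is not a scalar. This contradiction shows that $\|u_\e\|$ stays bounded as $\e\to0$. A degreewise limit point of $e^{u_\e}$ is then a metric with $K_H=\mu_0$. It is irreducible by the first step.

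If $\F$ is only semistable, then \eqref{eq:destab} forces $\eta=0$. So $\e\|u_\e\|\to0$, whether or not blow-up occurs. By \eqref{eq:reg}, the metrics $e^{u_\e}$ are the required approximate solutions. \qed

\section{An explicit description of the slope}\label{sec:slope}

In this section we prove Theorem~\ref{thm:hilb} and use it to decide stability in a family of examples. Let $\F$ be a subbundle of a trivial bundle. This means that $a=0$ and that $M\subseteq\C^r\otimes\HH$ is stable under the $z_i$.

\subsection{The Hilbert function}

In accordance with the Borel--Weil theorem, let $H^0(\F(k))$ be the space of those $s\in\C^r\otimes\Gamma_k$ with $ps=s$. By Lemma~\ref{lem:dem}, the spaces $\C^r\otimes\Gamma_k\xi$ form an increasing exhaustive filtration of $\C^r\otimes\HH$. The \emph{pole order} of a non-zero vector is the least $k$ for which it lies in $\C^r\otimes\Gamma_k\xi$. For a subsheaf $N$ put
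\[
N^{\le k}=N\cap(\C^r\otimes\Gamma_k\xi),\qquad P_N(k)=\sum\nolimits_dt^d\dim N_d^{\le k}.
\]
A graded right $\Gamma$-submodule $\mathcal N\subseteq\C^r\otimes\Gamma$ is \emph{$D$-saturated} if $sD\in\mathcal N$ implies $s\in\mathcal N$.

We need a version of the Poincar\'e--Perron theorem on difference equations.

\begin{lem}\label{lem:perron}
Let $T_n\colon V_n\to V_{n+1}$ be injective maps of finite-dimensional Hilbert spaces with $\sum_n\|T_nT_n^*-T_{n+1}^*T_{n+1}\|_1<\infty$. Call $\limsup_j\|T_{n+j-1}\cdots T_nv\|^{1/j}$ the \emph{rate} of $v\in V_n$. Then there is a positive Hilbert--Schmidt operator $T$, with $\|T_n\|_2\to\|T\|_2$, which has the following property. For $r>0$ outside its spectrum and all large $n$, the vectors of rate $<r$ form a subspace of $V_n$ whose codimension is the number of eigenvalues of $T$ above $r$.
\end{lem}

\begin{proof}
Embed $V_n$ in $V_{n+1}$ by the isometry in the polar decomposition of $T_n$. Extended by zero, the $T_n$ become positive operators on the completed union. By hypothesis $T_n^2$ converges in trace norm to some $T^2$. So $T_n\to T$ in norm.

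Let $\Pi$ be the spectral projection of $T$ for $(r,\infty)$, of rank $l$. Choose $\e<r/3$ so that the spectrum avoids $[r-3\e,r+3\e]$, and consider only $n$ so large that $\|T_n-T\|\le\e$. Then $T_n$ maps the non-zero vectors of the cone $\|\Pi v\|\ge\|(1-\Pi)v\|$ into its interior, and multiplies $\|\Pi v\|$ by at least $r+\e$. Outside the cone it multiplies $\|(1-\Pi)v\|$ by at most $r-\e$. So a non-zero vector has rate $<r$ exactly when its orbit never meets the cone.

For large $n$ the cone contains an $l$-dimensional subspace of $V_n$, so the codimension is at least $l$. Conversely, an $(l+1)$-dimensional subspace contains, for every $j$, a unit vector whose $j$th iterate is killed by $\Pi$. Its first $j$ iterates lie outside the cone. A limit point of these vectors has an orbit which avoids the interior of the cone, and hence the cone itself. So the codimension is at most $l$.
\end{proof}

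\begin{proof}[Proof of Theorem~\ref{thm:hilb}]
\emph{Subsheaves and submodules.} By Proposition~\ref{prop:inner}(4) and Lemma~\ref{lem:growth}, every $s\in\C^r\otimes\Gamma_k$ satisfies
\[
s\Gamma\xi=s\HH=\C\langle z\rangle s\xi.
\]
So $s\in H^0(\F(k))$ exactly when $s\xi\in M$. A subsheaf $N$ gives the $D$-saturated submodule $\bigoplus_k\{s\in\C^r\otimes\Gamma_k:s\xi\in N\}$, and an invariant graded submodule $\mathcal N$ gives the subsheaf $\mathcal N\xi$. These constructions are mutually inverse. Indeed, by Lemma~\ref{lem:dem}, two sections with the same value on $\xi$ differ by right multiplication by a power of $D$.

\emph{Only $z_1$ contributes to $J$.} We claim that $\tau(z_iz_i^*)<\infty$ for $i>1$. Write $D=c_{f_0,v_+}$, where $v_+$ is a highest weight vector of $V_\varpi$ and $f_0$ is dual to a lowest weight vector $v_-$. Since $X_i\triangleright y=D(X_i\triangleright D^*)$, we have $z_i=(D^*)^{-1}c_{f_0,v}^*$ for a vector $v$ of weight $\varpi-\gamma_i$.

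The operator $\pi'(c_{f_0,v})$ vanishes if $v$ is orthogonal to $U_{i_m}\cdots U_{i_2}v_-$. All weights of this opposite Demazure module are at most $s_{i_m}\cdots s_{i_2}w_0\varpi=\varpi-\gamma_1$. As $\gamma_1$ is the highest root, $\pi'(c_{f_0,v})=0$ for $i>1$. Since $U_{i_1}v_-$ is two-dimensional, only one term of the coproduct survives in $\pi(c_{f_0,v})$. It is $q^{\delta n_1}$ tensored with a bounded operator. Therefore $z_iz_i^*\le\mathrm{const}\cdot t^{-\delta(\lev-n_1)}$. This has finite trace $\tau$, because $d_j>\delta$ for $j>1$.

Now put $T_d=t^{(d+\delta)/2}z_1\colon N_d\to N_{d+\delta}$. From the claim and $\tau(|K^N|)<\infty$ we obtain
\begin{equation}\label{eq:T}
\sum_d\|T_dT_d^*-T_{d+\delta}^*T_{d+\delta}\|_1<\infty,\qquad J(N)=\lim_n\sum_{n-\delta<d\le n}\|T_d\|_2^2.
\end{equation}

\emph{Rates measure pole orders.} Let $s\xi\in N_d$ have pole order $k$, with $s\in\C^r\otimes\Gamma_k$. Write $T^{(j)}$ for the product of $j$ consecutive maps $T_d$. By Proposition~\ref{prop:inner}(4),
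\[
T^{(j)}s\xi=t^{j(d-k\delta)/2}\,s\,T^{(j)}\xi.
\]
By cyclicity and weights, $T^{(j)}\xi$ is a non-zero multiple of $|j\rangle\otimes\xi'$. As $j\to\infty$, the off-diagonal generators of $\mathcal O_{q_{i_1}}(\mathrm{SU}_2)$ tend to zero on $|j\rangle$, and the diagonal ones become unitary shifts. Hence
\[
\|s(|j\rangle\otimes\xi')\|\to\|\pi'(s)\xi'\|,
\]
which is non-zero by Lemma~\ref{lem:dem}(2). Thus the $T_d$ are injective, and $s\xi$ has rate $\kappa t^{(d-k\delta)/2}$, where $\kappa$ is the rate of $\xi$ in $\HH$.

By \eqref{eq:T}, Lemma~\ref{lem:perron} applies to each residue class of $d$ modulo $\delta$. The number $\kappa$ is finite, since the $T_d$ are uniformly bounded. It is positive, since otherwise the lemma would give $J(\HH)=0$, whereas $J(\HH)=c\rk\mathcal O$.

\emph{Counting.} Let $\nu_j(k)=\dim N^{\le k}_{k\delta+j}-\dim N^{\le k-1}_{k\delta+j}$. The map $z_1$ preserves rates, so it raises pole orders by exactly one. Hence $\nu_j(k)$ is non-decreasing in $k$. By Lemma~\ref{lem:perron}, the non-zero eigenvalues of the limit operators are the numbers $\kappa t^{j/2}$, with multiplicities $\lim_k\nu_j(k)$. So \eqref{eq:T} and monotone convergence give
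\begin{equation}\label{eq:RR}
J(N)=\kappa^2\lim_k\sum\nolimits_jt^j\nu_j(k)=\kappa^2\lim_kt^{-\delta k}\big(P_N(k)-P_N(k-1)\big).
\end{equation}
Since $P_N(k)\to\rk N$, summing the tail gives
\[
P_N(k)=\rk N-Ct^{\delta k}J(N)+o(t^{\delta k}),\qquad C=\kappa^{-2}t^\delta/(1-t^\delta).
\]
Finally substitute $J(N)=(c-\mu(N))\rk N$, and divide by the same formula for $\mathcal O$, whose slope is zero.
\end{proof}

\subsection{The quantum projective plane}

For $\mathcal O_q(\mathbb{CP}^2)$ we have $\delta=1$, and $\Gamma$ is a quantum polynomial ring in generators $D,s_1,s_2$. The vectors $s_1^as_2^b\xi$ form a basis of $\HH$, with degree $a+2b$ and pole order $a+b$. Every graded submodule $I\subseteq\HH$ of finite codimension defines a holomorphic bundle, because its projection differs from $1$ by a finite matrix. Classically such an ideal sheaf is not locally free.

Let $N\subseteq\HH$ be any non-zero graded submodule. The monomials of largest pole order in its homogeneous elements form a monomial ideal with the same function $P_N$. Let $b_0$ be the least exponent of $s_2$ in this ideal. Then $t^{-k}(P_N(k)-P_N(k-1))\to t^{b_0}/(1-t)$. Writing $r(N)=\rk N/\rk\mathcal O$, we get from \eqref{eq:RR}
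\[
\mu(N)=c\big(1-t^{b_0}/r(N)\big),\qquad r(N)\le t^{2b_0}.
\]
A proper subsheaf of $I$ with $b_0=0$ therefore has smaller slope than $I$. One with $b_0\ge1$ has slope at most $c(1-t^{-1})$, with equality for $s_2\HH$. So $I$ is stable if $r(I)>t$, and this condition is also necessary when $s_2\xi\in I$.

If $I$ has codimension $l$, then $r(I)\ge1-l(1-t)(1-t^2)$. By Theorem~\ref{thm:main}, every such $I$ carries a Hermite--Einstein metric once $l(1-q^4)<1$. These solutions are compact counterparts of the abelian instantons of Nekrasov and Schwarz \cite{NS}.

\begin{eg}
Let $I_l=s_1^l\HH+s_2\HH$, for $l\ge1$. Then $r(I_l)=1-(1-t^2)(1-t^l)$. So $I_l$ has an irreducible invariant Hermite--Einstein metric if and only if
\[
q^{2l-2}+q^{2l}>1.
\]
For $l=1$ this holds for every $q$. For $l=2$ it holds exactly when $q^2>(\sqrt5-1)/2$.
\end{eg}

\end{document}
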